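\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,esint}
\usepackage{enumerate}
\allowdisplaybreaks

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{proposition}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Sym}{\mathbb S}
\newcommand{\E}{\mathcal E}
\newcommand{\Lop}{\mathcal L}
\newcommand{\Nop}{\mathcal N}
\newcommand{\Tan}{\mathcal T}
\newcommand{\En}{\mathcal W}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\skp}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\dist}{dist}

\title[Planar power-law fluids at a no-slip wall]{H\"older continuity of the velocity gradient up to a no-slip wall for planar power-law fluids}
\author{Claude}
\date{Autonomous unpublished manuscript}

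\begin{document}

\begin{abstract}
We prove that the velocity gradient of an unsteady planar flow of a power-law fluid is H\"older continuous up to a no-slip boundary of class $C^{1,\gamma}$. This holds for every weak solution and every growth exponent $p>2$, and for every $p>1$ if the convective term is dropped. The viscosity may vanish or blow up at zero shear. The result was known for non-degenerate viscosities and $2\le p<4$. We read the system as an equation of porous medium type for the strain rate and prove two reverse H\"older inequalities, one in time and one along the wall. The first gives, in every dimension, a Schauder estimate for the time derivative with values in $L^2$. The second gives $C^{1,\alpha}$ regularity up to the boundary for the stationary planar $p$-Stokes system for all $p>1$.
\end{abstract}

\maketitle

\section{Introduction and main result}

This paper concerns the regularity, at a solid wall, of the velocity gradient of incompressible planar flows modelled on the \emph{power-law system}
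\begin{equation}\label{model}\tag{PL}
u_t+(u\cdot D)u-\diver\big(|\E u|^{p-2}\E u\big)+D\pi=f,\qquad \diver u=0 .
\end{equation}
Here $\E u=\frac12(Du+Du^T)$ is the strain rate and $1<p<\infty$. For $p=2$ these are the Navier--Stokes equations. Otherwise the viscosity $|\E u|^{p-2}$ depends on the flow. At the zeros of $\E u$ it vanishes if $p>2$, and the system is \emph{degenerate}. It blows up there if $p<2$, and the system is \emph{singular}.

In rheology \eqref{model} is the Ostwald--de Waele model. The exponent $p=\frac43$ is that of Glen's law for ice, and $p=3$ is that of Smagorinsky's eddy viscosity. Ladyzhenskaya \cite{Lad} proposed systems of this kind with $p>2$ as substitutes for the Navier--Stokes equations. The value of $Du$ on a wall determines the friction exerted on it. That value vanishes where the flow separates, so the degeneracy occurs on the wall itself.

Let $\Omega\subset\R^2$ be a bounded domain and $\Omega_T=\Omega\times(0,T)$. We study
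\begin{equation}\label{NS}
u_t+(u\cdot D)u-\diver S(\E u)+D\pi=f,\qquad\diver u=0\qquad\text{in }\Omega_T,
\end{equation}
and its Stokes approximation
\begin{equation}\label{St}
u_t-\diver S(\E u)+D\pi=g,\qquad\diver u=0\qquad\text{in }\Omega_T,
\end{equation}
both with the \emph{no-slip condition} $u=0$ on $\partial\Omega\times(0,T)$. The stress $S=DW$ is the gradient of a $C^1$ function $W$ on the space $\Sym$ of symmetric matrices, with $W(0)=0$ and $S(0)=0$. We assume that for some $0<\nu\le L$ and $\mu\in[0,1]$, and all $\xi\ne\zeta$ in $\Sym$,
\begin{equation}\label{structure}
\begin{aligned}
(S(\xi)-S(\zeta)):(\xi-\zeta)&\ge\nu\,(\mu+|\xi|+|\zeta|)^{p-2}|\xi-\zeta|^2,\\
|S(\xi)-S(\zeta)|&\le L\,(\mu+|\xi|+|\zeta|)^{p-2}|\xi-\zeta| .
\end{aligned}
\end{equation}
The prototype \eqref{model} has $\mu=0$. Carreau's law $(1+|\xi|^2)^{(p-2)/2}\xi$ and Ladyzhenskaya's law $\xi+|\xi|^{p-2}\xi$, $p>2$, have $\mu=1$. For the domain and the force we assume
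\begin{equation}\label{hyp}
\partial\Omega\in C^{1,\gamma},\qquad f\in C^\gamma([0,T];L^q(\Omega))\qquad\text{for some }\gamma\in(0,1),\ q\in(2,\infty).
\end{equation}

\subsection{Weak solutions}
Let $H$ and $X$ be the closures of the divergence-free fields of $C_c^\infty(\Omega)$ in $L^2$ and in $W^{1,p}\cap L^2$, respectively. Given $g\in L^1(0,T;L^2(\Omega))$, we call
\[
u\in C([0,T];H)\cap L^p(0,T;X)
\]
a \emph{weak solution} to \eqref{St} if
\[
\iint_{\Omega_T}-u\cdot\phi_t+S(\E u):\E\phi\,dxdt=\iint_{\Omega_T}g\cdot\phi\,dxdt
\]
for all divergence-free $\phi\in C_c^\infty(\Omega_T)$. This definition makes sense in every dimension and on every time interval.

A weak solution to \eqref{NS} is a weak solution to \eqref{St} with $g=f-(u\cdot D)u$. If $p>2$, Morrey's embedding gives
\begin{equation}\label{conv}
\norm{(v\cdot D)w}_{L^p}\le c\norm{Dv}_{L^p}\norm{Dw}_{L^p}\qquad\text{for }v,w\in X,
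\end{equation}
so $g\in L^1(0,T;L^2(\Omega))$ automatically. These are the usual finite-energy solutions, and they exist for every initial value in $H$ \cite{Lad,Lions}. Our main result is the following.

\begin{thm}[H\"older continuity up to the wall]\label{thm:main}
Assume \eqref{structure} and \eqref{hyp}. Let $u$ be either
\begin{enumerate}[\rm(a)]
\item a weak solution to \eqref{NS}, with $2<p<\infty$, or
\item a weak solution to \eqref{St} with $g=f$, with $1<p<\infty$.
\end{enumerate}
Then, for an exponent $\alpha=\alpha(p,\nu,L,q,\gamma)>0$,
\[
Du\in C^\alpha(\overline\Omega\times[t_1,t_2])\qquad\text{whenever }0<t_1<t_2<T .
\]
\end{thm}

Only finite energy is required of $u(0)$. The estimates behind Theorem~\ref{thm:main} also control the initial layer.

\begin{thm}[Lipschitz bound and uniqueness]\label{thm:unique}
In case {\rm(a)}, for every $\kappa>\frac1{p-1}$ there is a constant $C$ such that
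\[
\norm{Du(t)}_{L^\infty(\Omega)}\le Ct^{-\kappa}\qquad\text{for }0<t\le T/2 .
\]
Moreover, $u$ is the only weak solution with initial value $u(0)$.
\end{thm}

Both theorems come from two quantitative results. Theorem~\ref{thm:time} is a Schauder estimate in time for \eqref{St}, valid in any bounded open subset of $\R^n$. Theorem~\ref{thm:steady} is a global $C^{1,\alpha}$ estimate for the stationary planar system. Each holds for all $p>1$, uniformly in $\mu\in[0,1]$.

\subsection{Novelty and Significance}
For planar parabolic systems of quadratic growth, Ne\v cas \& \v Sver\'ak \cite{NS} obtained H\"older continuous gradients in two steps. One first bounds $u_t$ in $L^\infty(L^{2+\eps})$, and then treats each time slice as an elliptic system. We keep this division.

For fluids, Kaplick\'y, M\'alek \& Star\'a \cite{KMS02} treated periodic flows with $\mu>0$ under the restriction $p>\frac43$. At a no-slip wall, the best result we know of is due to Kaplick\'y \cite{Kap}, and requires
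\[
\mu>0\qquad\text{and}\qquad 2\le p<4 .
\]
For perfect slip see Tich\'y \cite{Tichy}. Theorem~\ref{thm:main} removes the upper bound on $p$ and the condition $\mu>0$. For the Stokes system it removes the lower bound as well. The classical uniqueness proofs \cite{Lad,Lions} use a Newtonian part of the stress, which Theorem~\ref{thm:unique} does not need.

At the wall, the stationary problem was also incompletely understood. H\"older continuity of $Du$ up to the boundary was proved in \cite{KMS99} for $\mu>0$ and $p>\frac32$, with convection. For $\mu=0$, the results of Wolf \cite{Wolf} and of Diening, Kaplick\'y \& Schwarzacher \cite{DKS} are interior ones. The usual approach recovers normal derivatives from tangential ones through the equation, and the pressure causes a loss in this step; see the discussion in \cite{BR}.

Our reading of the system is suggested by the work of Gianazza \& Schwarzacher \cite{GS} on the fast diffusion equation. For a shear flow $u=(U(x_2,t),0)$ with $f=0$, system \eqref{model} gives
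\[
z_t=c_p\,\partial_2^2\big(|z|^{m-1}z\big),\qquad z=\partial_2U,\quad m=p-1 .
\]
In general the strain rate solves a nonlocal system of this porous medium type. One cannot subtract constants from solutions of such equations. It is shown in \cite{GS} that their energy estimates improve themselves nevertheless. The deviation from a reference state is measured by a relative energy, the equation is used to compare states at different times, and the geometry is adapted to the solution so that the resulting reverse H\"older inequality is homogeneous. We also prove reverse H\"older inequalities, for the strain rate, in the two directions whose translations preserve the no-slip condition.

The first direction is time. With $V(\xi)=(\mu+|\xi|)^{(p-2)/2}\xi$, we show that for a time-independent force
\[
\fint_{I}\norm{\partial_tV(\E u)}_{L^2(\Omega)}^2\,dt\le c\,\bigg(\fint_{3I}\norm{\partial_tV(\E u)}_{L^2(\Omega)}\,dt\bigg)^2 .
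\]
Our cylinders are whole slabs $\Omega\times I$. Therefore no pressure appears, and we do not need the covering by sub-intrinsic cylinders of \cite{GS}. Oscillation is measured by the distance $\norm{V(\E u(t))-V(\E u(s))}_{L^2}$ between two times. The degenerate and non-degenerate regimes are handled together by the shifted $N$-functions of \cite{DE,DK}. The outcome is $u_t\in C^\beta(L^2)$. The closest earlier result is that of Frehse \& Schwarzacher \cite{FS}, who used the variational structure to obtain fractional derivatives of $u_t$ in an $L^2$ scale, of order up to one half in time. This just fails to give continuity. A Gehring argument in time was applied to power-law fluids, at the level of the basic energy, in \cite{BKP}.

The second direction is tangential to the wall. We never estimate a normal derivative. We show instead that a solution whose strain rate varies little along the wall is close to a Couette--Poiseuille flow, and hence, on a smaller scale, to a simple shear. Together with a tangential energy estimate this gives an inequality of reverse H\"older type on lines parallel to the wall. We iterate it by Widman's hole filling \cite{Wid}. In both directions, forces are then added by Campanato's comparison method.

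For $p<2$ the convective term is supercritical with respect to the energy, and we do not prove regularity of all weak solutions to \eqref{NS}. For $p\le2$ we obtain regular steady flows if $p>\frac32$ (Corollary~\ref{cor:steady}) and a regularity criterion for unsteady ones (Corollary~\ref{cor:crit}).

\section{Preliminaries}

\subsection{Notation}
We write $I_\rho(t_o)=(t_o-\rho,t_o+\rho)$ and denote balls by $B_\rho(x_o)$. Centres are omitted when they are clear. The mean of $F$ over $U$ is $(F)_U=\fint_UF$. The norm of $L^s(\Omega)$ is $\norm{\cdot}_s$, while $\norm{\cdot}$ and $\skp{\cdot}{\cdot}$ refer to $L^2(\Omega)$.

In the plane, a divergence-free field is locally of the form $D^\perp\psi=(\partial_2\psi,-\partial_1\psi)$. Its strain rate $\Lop\psi:=\E D^\perp\psi$ has the entries
\[
(\Lop\psi)_{11}=-(\Lop\psi)_{22}=\partial_1\partial_2\psi,\qquad(\Lop\psi)_{12}=\tfrac12(\partial_2^2\psi-\partial_1^2\psi).
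\]
Let $Q_r=(-r,r)\times(0,r)$. We call $\psi\in W^{2,p}(Q_r)$ \emph{clamped} if $\psi$ and $D\psi$ vanish on $\{x_2=0\}$. The line of \emph{simple shears} is
\[
\Sigma=\{\zeta\in\Sym:\zeta_{11}=\zeta_{22}=0\}.
\]

\subsection{Constants and data}
The \emph{data} are $p,\nu,L$ and the dimension. Unless we say otherwise, $c$ depends only on the data, and further dependences are shown by subscripts. We write $A\sim B$ if $c^{-1}A\le B\le cA$. No constant $c$ depends on $\mu$.

\subsection{Auxiliary results}
For $a\ge0$ let
\[
\vp_a(t)=\int_0^t(\mu+a+s)^{p-2}s\,ds\sim(\mu+a+t)^{p-2}t^2,
\]
and let $\vp_a^*$ be the conjugate of this convex function. Thus $\vp_a$ is quadratic in the non-degenerate regime $t\le\mu+a$ and behaves like $t^p$ in the degenerate regime $t\ge\mu+a$. For $\lambda\ge1$,
\[
\vp_a(\lambda t)\le\lambda^{\max\{2,p\}}\vp_a(t),\qquad\vp^*_a(\lambda t)\le\lambda^{\max\{2,p'\}}\vp^*_a(t).
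\]
Hence Young's inequality $st\le\eps\vp_a(s)+c_\eps\vp_a^*(t)$ holds uniformly in $a$, also with $\eps$ and $c_\eps$ exchanged.

The map $V$ is a bijection of $\Sym$ with $V(\Sigma)=\Sigma$, and $1+|V(\xi)|^2\sim1+|\xi|^p$. On bounded sets its inverse is H\"older continuous with exponent $\min\{1,2/p\}$, uniformly in $\mu$.

\begin{lemma}\label{lem:alg}
For all $\xi,\xi',\zeta\in\Sym$, $t\ge0$ and $\eps>0$,
\begin{equation}\label{equiv}
\begin{aligned}
|V(\xi)-V(\zeta)|^2&\sim(S(\xi)-S(\zeta)):(\xi-\zeta)\sim\vp_{|\zeta|}(|\xi-\zeta|)\\
&\sim\vp^*_{|\zeta|}(|S(\xi)-S(\zeta)|)\sim W(\xi)-W(\zeta)-S(\zeta):(\xi-\zeta),
\end{aligned}
\end{equation}
\begin{equation}\label{three}
|S(\xi)-S(\zeta)|\,|\xi'-\zeta|\le\eps|V(\xi')-V(\zeta)|^2+c_\eps|V(\xi)-V(\zeta)|^2,
\end{equation}
\begin{equation}\label{shift}
\begin{aligned}
\vp_{|\zeta|}(t)&\le c_\eps\vp_{|\xi|}(t)+\eps|V(\xi)-V(\zeta)|^2,\\
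\vp^*_{|\zeta|}(t)&\le c_\eps\vp^*_{|\xi|}(t)+\eps|V(\xi)-V(\zeta)|^2 .
\end{aligned}
\end{equation}
\end{lemma}

\begin{proof}
These facts go back to \cite{DE,DK}. The first three equivalences in \eqref{equiv} are collected in \cite[Section~2.2]{DKS}. By them, the last expression in \eqref{equiv} is comparable to $\int_0^1\vp_{|\zeta|}(s|\xi-\zeta|)\frac{ds}s\sim\vp_{|\zeta|}(|\xi-\zeta|)$. Estimate \eqref{three} is Young's inequality for $\vp_{|\zeta|}$.

Let $\delta\in(0,1)$. If $t\le\delta|\xi-\zeta|$, then $\vp_{|\zeta|}(t)\le\delta\vp_{|\zeta|}(|\xi-\zeta|)$. Otherwise $\mu+|\xi|+t$ and $\mu+|\zeta|+t$ agree up to the factor $1+1/\delta$. This proves the first line of \eqref{shift}. The second follows by exchanging $\xi$ and $\zeta$ and taking conjugates.
\end{proof}

Let $\vp$ be one of the functions $\vp_a$, or $t^p$. On balls and squares $U$ we have Korn's inequality \cite[Theorem~6.13]{DRS}
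\begin{equation}\label{korn0}
\int_U\vp(|Dv-(Dv)_U|)\,dx\le c\int_U\vp(|\E v-(\E v)_U|)\,dx .
\end{equation}
We also use its classical form $\norm{Dv}_p\le c\norm{\E v}_p$ for fields with zero boundary values.

\begin{lemma}\label{lem:korn}
If $\psi$ is clamped in $Q_r$, then
\[
\int_{Q_r}\vp\big(|D^2\psi|+r^{-1}|D\psi|\big)\,dx\le c\int_{Q_r}\vp(|\Lop\psi|)\,dx .
\]
\end{lemma}

\begin{proof}
Extend $v=D^\perp\psi$ by zero to $U=(-r,r)^2$. Since $Dv=0$ on half of $U$, the left-hand side of \eqref{korn0} also controls $|U|\,\vp(|(Dv)_U|)$. This bounds $D^2\psi$. For $D\psi$, integrate along vertical lines and use Jensen's inequality.
\end{proof}

The next lemma holds for any bounded open $\Omega\subset\R^n$, $n\ge2$. Replacing $g$ by its orthogonal projection onto $H$ does not change the weak solutions. So in estimates that involve only $L^2$ norms of $g$, we may assume that $g$ takes values in $H$. Put $\En(v)=\int_\Omega W(\E v)\,dx$ on $X$ and $\En=+\infty$ on $H\setminus X$.

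\begin{lemma}\label{lem:flow}
{\rm(a)} Let $u,v$ be weak solutions to \eqref{St} with forces $g,\tilde g$, and let $w=u-v$. For $t_1<t_2$,
\begin{equation}\label{diff}
\norm{w(t_2)}^2+\frac1c\int_{t_1}^{t_2}\norm{V(\E u)-V(\E v)}^2dt\le\norm{w(t_1)}^2+2\int_{t_1}^{t_2}\skp{g-\tilde g}{w}\,dt .
\end{equation}
{\rm(b)} If $g\in L^2(0,T;H)$, then each initial value in $H$ gives exactly one weak solution $u$. It belongs to $W^{1,2}_{\rm loc}(0,T;H)$, and $h=g-u_t$ satisfies, for a.e.\ $t$,
\begin{equation}\label{slice}
\int_\Omega S(\E u(t)):\E\phi\,dx=\skp{h(t)}{\phi}\qquad\text{for all }\phi\in X .
\end{equation}
The function $\En(u(t))$ is locally absolutely continuous in $(0,T)$, with derivative $\skp{h}{u_t}$.
\end{lemma}

\begin{proof}
Since $w_t\in L^{p'}(X')+L^1(H)$, mollification in time allows us to test with $w$, and \eqref{equiv} gives (a). The functional $\En$ is convex, densely defined and, by Korn's inequality, lower semicontinuous on $H$. Identity \eqref{slice} says that $h(t)\in\partial\En(u(t))$. By \cite[Th\'eor\`eme~3.6 and Lemme~3.3]{Brezis}, the inclusion $u_t+\partial\En(u)\ni g$ has a solution in $C([0,T];H)$ with the properties in (b) and with $\En(u)\in L^1(0,T)$. It is a weak solution, and by (a) it is the only one.
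\end{proof}

Finally we recall two iteration lemmas; see \cite[Lemma~6.1]{Giusti} and \cite[Chapter~III, Lemma~2.1]{Giaq}.

\begin{lemma}\label{lem:iter}
Let $Y\ge0$ be a bounded function.

{\rm(a)} If $Y(\rho)\le\frac12Y(r)+A(r-\rho)^{-k}$ for $\frac12\le\rho<r\le\frac34$, then $Y(\frac12)\le c_kA$.

{\rm(b)} Let $Y$ be nondecreasing and $0<l<k$. If $Y(\rho)\le A(\rho/r)^kY(r)+Br^l$ for $0<\rho\le r\le R$, then $Y(\rho)\le c_{A,k,l}\big[(\rho/R)^lY(R)+B\rho^l\big]$.
\end{lemma}

\section{Energy Estimates}

\subsection{Time slabs}\label{sec:slab}
Here $\Omega\subset\R^n$ is any bounded open set and $u$ is a weak solution to \eqref{St}. We abbreviate $V(t)=V(\E u(t))$, and define the intrinsic distance and the excess by
\[
d(t,s)=\norm{V(t)-V(s)},\qquad E(I)=\fint_I\norm{V-(V)_I}^2dt=\frac12\fint_I\fint_Id(t,s)^2\,ds\,dt .
\]
Note that $|I|\,E(I)$ increases with $I$. The first lemma combines a relative energy estimate with a comparison of different times. It resembles Lemmas~4.1 and~6.1 of \cite{GS}.

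\begin{lemma}\label{lem:rel}
Let $g\in L^2(0,T;H)$. For a.e.\ $s_1$, every $s_2\in(s_1,T)$ and $J=(s_1,s_2)$,
\begin{equation}\label{rel}
d(s_2,s_1)^2+\int_J\norm{u_t-(u_t)_J}^2dt\le c\fint_Jd(t,s_1)^2dt+c\int_J\norm{g-(g)_J}^2dt .
\end{equation}
Consequently, if $I_{2\rho}\subset(0,T)$,
\begin{equation}\label{rel2}
\fint_{I_\rho}\norm{u_t-(u_t)_{I_\rho}}^2dt\le\frac c\rho E(I_{2\rho})+c\fint_{I_{2\rho}}\norm{g-(g)_{I_{2\rho}}}^2dt .
\end{equation}
\end{lemma}

\begin{proof}
Let \eqref{slice} hold at $s_1$. By \eqref{equiv} and Lemma~\ref{lem:flow}(b),
\begin{align*}
d(s_2,s_1)^2&\sim\En(u(s_2))-\En(u(s_1))-\skp{h(s_1)}{u(s_2)-u(s_1)}\\
&=\int_J\skp{h(t)-h(s_1)}{u_t(t)}\,dt .
\end{align*}
Put $k=(u_t)_J=(u(s_2)-u(s_1))/|J|$, which lies in $X$, and split $u_t=(u_t-k)+k$. Since $u_t-k$ has mean zero on $J$ and $h=g-u_t$,
\begin{align*}
\int_J\skp{h(t)-h(s_1)}{u_t-k}\,dt&=\int_J\skp{g-(g)_J}{u_t-k}\,dt-\int_J\norm{u_t-k}^2dt\\
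&\le\frac12\int_J\norm{g-(g)_J}^2dt-\frac12\int_J\norm{u_t-k}^2dt .
\end{align*}
For the other part, test \eqref{slice} with $k$ and use \eqref{three}. For a.e.\ $t$ this gives
\begin{equation}\label{switch}
|J|\,|\skp{h(t)-h(s_1)}{k}|\le\eps\,d(s_2,s_1)^2+c_\eps\,d(t,s_1)^2 .
\end{equation}
Averaging over $J$ and taking $\eps$ small proves \eqref{rel}.

For \eqref{rel2}, let the intervals be centred at $t_o$. Take $s_2=t_o+\rho$ and average \eqref{rel} over $s_1\in(t_o-2\rho,t_o-\rho)$. Then use that the mean value minimizes the quadratic deviation.
\end{proof}

\begin{lemma}\label{lem:cacc-t}
Let $u$ be a weak solution on $I_{3\rho}$ with a force that does not depend on time. Then $V\in W^{1,2}_{\rm loc}(I_{3\rho};L^2(\Omega))$ and
\[
\int_{I_\rho}\norm{\partial_tV}^2dt\le\frac c\rho\,E(I_{3\rho}).
\]
\end{lemma}

\begin{proof}
Let the centre be $0$. Apply \eqref{diff} to $u(\cdot+\tau)$ and $u$, divide by $\tau^2$, and let $\tau\to0$. If $u$ is differentiable at $t_1<t_2$, we obtain $V\in W^{1,2}(t_1,t_2;L^2(\Omega))$ and
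\[
\frac1c\int_{t_1}^{t_2}\norm{\partial_tV}^2dt\le\norm{u_t(t_1)}^2-\norm{u_t(t_2)}^2 .
\]
Take $s_1\in(-3\rho,-2\rho)$ and $s_2=2\rho$, with $J$ and $k$ as in the previous proof. As the force is constant, $u_t(t_1)-u_t(t_2)=h(t_2)-h(t_1)$. By \eqref{switch}, for a.e.\ $t_1,t_2$,
\begin{align*}
\norm{u_t(t_1)}^2-\norm{u_t(t_2)}^2&\le\norm{u_t(t_1)-k}^2+2\skp{h(t_2)-h(t_1)}{k}\\
&\le\norm{u_t(t_1)-k}^2+\frac c\rho\big[d(t_1,s_1)^2+d(t_2,s_1)^2+d(s_2,s_1)^2\big].
\end{align*}
Average over $t_1\in(-2\rho,-\rho)$ and $t_2\in(\rho,2\rho)$, and apply \eqref{rel}. We get
\[
\int_{I_\rho}\norm{\partial_tV}^2dt\le\frac c\rho\fint_{I_{3\rho}}d(t,s_1)^2dt .
\]
It remains to average over $s_1$.
\end{proof}

\subsection{A flat wall}
We return to the plane. A clamped function $\chi$ is a \emph{wall solution} in $Q_R$ if
\begin{equation}\label{flat}
\int_{Q_R}S(\Lop\chi):\Lop\phi\,dx=0\qquad\text{for all }\phi\in W_0^{2,p}(Q_R).
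\end{equation}
For such $\chi$ we write $\xi=\Lop\chi$ and
\[
\Phi(r)=\min_{\zeta\in\Sigma}\fint_{Q_r}|V(\xi)-V(\zeta)|^2dx,\qquad G(r)=\int_{Q_r}|\partial_1V(\xi)|^2dx .
\]
The equation and both quantities are invariant under the rescaling $\chi\mapsto r^{-2}\chi(r\,\cdot)$.

\begin{lemma}\label{lem:cacc-x}
If $\chi$ is a wall solution in $Q_R$, then $\partial_1V(\xi)\in L^2(Q_{R/2})$ and $G(R/2)\le c\,\Phi(R)$.
\end{lemma}

\begin{proof}
Let $R=1$, let $\zeta$ attain $\Phi=\Phi(1)$, and put $a=|\zeta|$. The function $\psi=\chi-\zeta_{12}x_2^2$ is clamped and $\Lop\psi=\xi-\zeta$. For $0<\tau<\frac18$ let $\Delta_\tau$ be the difference quotient in the direction $e_1$. Set $m=|D^2\psi|+|D\psi|$ and
\[
b(x)=m(x)+m(x+\tau e_1)+\int_0^1m(x+s\tau e_1)\,ds,\qquad
\hat S(x)=\int_0^1S(\xi(x+s\tau e_1))\,ds-S(\zeta).
\]
By Lemma~\ref{lem:korn}, \eqref{equiv} and Jensen's inequality,
\begin{equation}\label{bS}
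\int_{Q_{3/4}}\vp_a(b)+\vp_a^*(|\hat S|)\,dx\le c\,\Phi .
\end{equation}
The weight $\omega=\mu+|\xi|+|\xi(\cdot+\tau e_1)|$ satisfies $\omega\le c(\mu+a+b)$, and $|\Delta_\tau V(\xi)|^2\sim\omega^{p-2}|\Delta_\tau\xi|^2$. Put $Y(\rho)=\int_{Q_\rho}|\Delta_\tau V(\xi)|^2dx$.

Let $\frac12\le\rho<r\le\frac34$ and $\Lambda=(r-\rho)^{-3}$. Choose $0\le\eta\in C_c^\infty((-r,r)^2)$ with $\eta=1$ on $Q_\rho$ and $|D^j\eta|\le c\Lambda$ for $j\le3$. Testing \eqref{flat} with $\Delta_{-\tau}(\eta\Delta_\tau\psi)$ gives
\begin{equation}\label{YZ}
Y(\rho)\le c\,\bigg|\int_{Q_r}\Delta_\tau S(\xi):Z\,dx\bigg|,\qquad Z=\Lop(\eta\Delta_\tau\psi)-\eta\Lop\Delta_\tau\psi .
\end{equation}
The commutator $Z$ contains at most first derivatives of $\Delta_\tau\psi$. Therefore
\[
|Z|\le c\Lambda b,\qquad|\partial_1Z|\le c\Lambda\big(b+|D^2\Delta_\tau\psi|\big).
\]
If $p\ge2$, then by \eqref{structure}
\[
|\Delta_\tau S(\xi)|\,|Z|\le c\Lambda|\Delta_\tau V(\xi)|\,(\mu+a+b)^{\frac{p-2}2}b\le\eps|\Delta_\tau V(\xi)|^2+c_\eps\Lambda^2\vp_a(b).
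\]
If $p<2$, we use $\Delta_\tau S(\xi)=\partial_1\hat S$ and integrate by parts in $x_1$. Young's inequality, \eqref{bS}, and Lemma~\ref{lem:korn} for the clamped function $\Delta_\tau\psi$ give
\[
\bigg|\int_{Q_r}\hat S:\partial_1Z\,dx\bigg|\le\eps\int_{Q_r}\vp_a(|\Delta_\tau\xi|)\,dx+c_\eps\Lambda^{p'}\Phi .
\]
Where $|\Delta_\tau\xi|\le b$, the last integrand is at most $\vp_a(b)$. Elsewhere, since $p<2$, it is at most $c(\mu+a+b)^{p-2}|\Delta_\tau\xi|^2\le c|\Delta_\tau V(\xi)|^2$.

In both cases, for small $\eps$, \eqref{YZ} becomes $Y(\rho)\le\frac12Y(r)+c\Lambda^{\max\{2,p'\}}\Phi$. Lemma~\ref{lem:iter}(a) gives $Y(\frac12)\le c\,\Phi$, and we let $\tau\to0$.
\end{proof}

\section{Constructing Proper Shear Flows}

If the strain rate of a wall solution does not depend on $x_1$, then it has zero diagonal and the shear stress is affine in $x_2$. These are the Couette--Poiseuille flows. We need a stable version of this fact, in terms of the tangential oscillation
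\[
\Tan(r)=\fint_0^r\fint_{-r}^r\fint_{-r}^r|V(\xi(x_1,x_2))-V(\xi(y_1,x_2))|^2\,dy_1\,dx_1\,dx_2\le4\Phi(r).
\]
The reference shear on the smaller scale is selected through its stress.

\begin{proposition}\label{prop:shear}
Let $\chi$ be a wall solution in $Q_r$. For every $\theta\in(0,\frac14]$,
\[
\Phi(\theta r)\le c\,\theta\,\Phi(r)+c_\theta\,\Tan(r).
\]
\end{proposition}

\begin{proof}
Let $r=1$, $\Phi=\Phi(1)$ and $\Tan=\Tan(1)$. Let $\zeta$ attain $\Phi$ and put $a=|\zeta|$. We call a quantity \emph{negligible} if, for every $\eps>0$, it is at most $\eps\Phi+c_\eps\Tan$. Sums and fixed multiples of negligible quantities are negligible, and each is at most $c\,\Phi$.

Write $\xi=\xi(x_1,x_2)$ and $\xi'=\xi(y_1,x_2)$. By \eqref{shift} and \eqref{equiv},
\[
\vp_a(|\xi-\xi'|)+\vp_a^*(|S(\xi)-S(\xi')|)\le c_\eps|V(\xi)-V(\xi')|^2+\eps|V(\xi)-V(\zeta)|^2 .
\]
Let $\bar\xi(x_2)$ and $\bar S(x_2)$ be the means of $\xi$ and $S(\xi)$ over $x_1\in(-1,1)$, and let $P=S(\xi)-\bar S$. Jensen's inequality shows that
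\begin{equation}\label{negl}
\int_{Q_1}\vp_a(|\xi-\bar\xi|)+\vp_a^*(|P|)\,dx\quad\text{is negligible.}
\end{equation}

\emph{Step 1: the diagonal of $\xi$.} The function $\psi=\chi(\cdot+\frac12e_1)-\chi$ is clamped in $Q_{1/2}$, and
\[
\Lop\psi=(\xi-\bar\xi)(\cdot+\tfrac12e_1)-(\xi-\bar\xi).
\]
By Lemma~\ref{lem:korn} and \eqref{negl}, $\int_{Q_{1/2}}\vp_a(|\partial_2\psi|)\,dx$ is negligible. Since $\xi_{11}=\partial_1\partial_2\chi$,
\[
\partial_2\psi(x)=\tfrac12\bar\xi_{11}(x_2)+\int_0^{1/2}(\xi-\bar\xi)_{11}(x+se_1)\,ds .
\]
Solving for $\bar\xi_{11}$ and using \eqref{negl} again, we find that
\begin{equation}\label{negl1}
\int_{Q_{1/2}}\vp_a(|\xi_{11}|)\,dx\quad\text{is negligible.}
\end{equation}

\emph{Step 2: the shear stress.} Fix $\varrho\in C_c^\infty(-1,1)$ with integral $1$. Test \eqref{flat} with $\varrho(x_1)\vartheta(x_2)$, where $\vartheta\in C_c^\infty(0,1)$. As $\varrho'$ and $\varrho''$ have integral zero, we obtain $(\bar S_{12}+P_0)''=P_1'+P_2$ in the sense of distributions on $(0,1)$, where
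\[
P_0=\int\varrho P_{12}\,dx_1,\qquad P_1=\int\varrho'(P_{11}-P_{22})\,dx_1,\qquad P_2=\int\varrho''P_{12}\,dx_1 .
\]
Integrate twice. There are $A_0,A_1\in\R$ such that $F:=S_{12}(\xi)-A_0-A_1x_2$ satisfies
\[
|F(x)|\le|P(x)|+c\int_{-1}^1|P(y_1,x_2)|\,dy_1+c\int_{Q_1}|P|\,dy .
\]
By \eqref{negl} and Jensen's inequality,
\begin{equation}\label{negl2}
\int_{Q_1}\vp_a^*(|F|)\,dx\quad\text{is negligible.}
\end{equation}
Together with \eqref{equiv}, this gives $\int_{Q_1}\vp_a^*(|A_0-S_{12}(\zeta)+A_1x_2|)\,dx\le c\,\Phi$. The $L^1$ norm of an affine function controls its coefficients, so
\begin{equation}\label{coeff}
\vp_a^*(|A_0-S_{12}(\zeta)|)+\vp_a^*(|A_1|)\le c\,\Phi .
\end{equation}

\emph{Step 3: the new shear.} By \eqref{structure}, the continuous function $S_{12}$ maps $\Sigma$ onto $\R$. Choose $\hat\zeta\in\Sigma$ with $S_{12}(\hat\zeta)=A_0$. Then
\[
\vp_a(|\hat\zeta-\zeta|)\sim(S(\hat\zeta)-S(\zeta)):(\hat\zeta-\zeta)\le c\,|A_0-S_{12}(\zeta)|\,|\hat\zeta-\zeta| .
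\]
Young's inequality and \eqref{coeff} give $|V(\hat\zeta)-V(\zeta)|^2\le c\,\Phi$. Hence, by \eqref{shift}, \eqref{coeff} and \eqref{equiv},
\begin{equation}\label{newshear}
\vp^*_{|\hat\zeta|}(|A_1|)+\int_{Q_1}\vp_a(|\xi-\hat\zeta|)+\vp_a^*(|S(\xi)-S(\hat\zeta)|)\,dx\le c\,\Phi .
\end{equation}
Split the product $(S(\xi)-S(\hat\zeta)):(\xi-\hat\zeta)$ into its off-diagonal and diagonal parts, and recall that $\xi_{22}=-\xi_{11}$. On $Q_\theta$ we get
\[
|V(\xi)-V(\hat\zeta)|^2\le c\,\theta|A_1|\,|\xi-\hat\zeta|+c\,\Upsilon,\qquad
\Upsilon:=|F|\,|\xi-\hat\zeta|+|S(\xi)-S(\hat\zeta)|\,|\xi_{11}| .
\]
By Young's inequality for $\vp_{|\hat\zeta|}$, the convexity of $\vp^*_{|\hat\zeta|}$ and \eqref{newshear}, the first term on the right is at most $\frac12|V(\xi)-V(\hat\zeta)|^2+c\,\theta\,\Phi$. By Young's inequality for $\vp_a$ and \eqref{newshear},
\[
\int_{Q_{1/2}}\Upsilon\,dx\le\eps\Phi+c_\eps\int_{Q_{1/2}}\vp_a^*(|F|)+\vp_a(|\xi_{11}|)\,dx
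\]
for every $\eps>0$. So this integral is negligible by \eqref{negl1} and \eqref{negl2}. Altogether,
\[
\Phi(\theta)\le\fint_{Q_\theta}|V(\xi)-V(\hat\zeta)|^2dx\le c\,\theta\,\Phi+c\,\theta^{-2}(\eps\Phi+c_\eps\Tan),
\]
and we take $\eps=\theta^3$.
\end{proof}

\section{Reverse H\"older Inequalities}

We now derive one inequality in each direction and turn it into a decay estimate.

\subsection{The Time Direction}
The setting is that of Section~\ref{sec:slab}.

\begin{proposition}\label{prop:decay-t}
Let $u$ be a weak solution to \eqref{St} on $I_R$ with a force that does not depend on time. Then
\begin{equation}\label{RH-t}
\fint_{I_\rho(s)}\norm{\partial_tV}^2dt\le c\,\bigg(\fint_{I_{3\rho}(s)}\norm{\partial_tV}\,dt\bigg)^2\qquad\text{whenever }I_{3\rho}(s)\Subset I_R .
\end{equation}
Moreover, there is $\beta_o\in(0,\frac12)$, depending only on the data, such that
\begin{equation}\label{decay-t}
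E(I_\rho)\le c\,(\rho/R)^{1+2\beta_o}E(I_R)\qquad\text{for }0<\rho\le R .
\end{equation}
\end{proposition}

\begin{proof}
Let $F=\norm{\partial_tV}$. On any interval $I\Subset I_R$ we have $d(t,s)\le\int_IF$, so $E(I)\le(\int_IF)^2$. Thus Lemma~\ref{lem:cacc-t} gives \eqref{RH-t}.

By Gehring's lemma (\cite{Gehring}; see \cite[Theorem~6.6]{Giusti}), \eqref{RH-t} implies the first of the inequalities
\[
\bigg(\fint_{I_{R/12}}F^\sigma dt\bigg)^{2/\sigma}\le c\fint_{I_{R/4}}F^2dt\le\frac c{R^2}E(I_R)
\]
for some $\sigma>2$ depending only on the data. The second is Lemma~\ref{lem:cacc-t}. For $\rho\le R/12$, H\"older's inequality now gives
\[
E(I_\rho)\le\bigg(\int_{I_\rho}F\,dt\bigg)^2\le c\,(\rho/R)^{2-2/\sigma}E(I_R).
\]
This is \eqref{decay-t} with $\beta_o=\frac12-\frac1\sigma$. For larger $\rho$ the claim is trivial.
\end{proof}

\subsection{The Tangential Direction}

\begin{proposition}\label{prop:decay-x}
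Let $\chi$ be a wall solution in $Q_R$. For $r\le R/2$ and $\theta\in(0,\frac14]$,
\begin{equation}\label{RH-x}
G(\theta r/2)+\Phi(\theta r)\le c\,\theta\,\Phi(r)+c_\theta\fint_0^r\bigg(\int_{-r}^r|\partial_1V(\xi)|\,dx_1\bigg)^2dx_2 .
\end{equation}
Moreover, there is $\alpha_o>0$, depending only on the data, such that
\begin{equation}\label{decay-x}
\Phi(\rho)\le c\,(\rho/R)^{2\alpha_o}\Phi(R)\qquad\text{for }0<\rho\le R .
\end{equation}
\end{proposition}

\begin{proof}
The last integral in \eqref{RH-x} dominates $\Tan(r)$. So \eqref{RH-x} follows from Lemma~\ref{lem:cacc-x} and Proposition~\ref{prop:shear}.

Fix $\theta$ so that $c\,\theta\le\frac14$ in \eqref{RH-x}, and let $\delta=\theta^N$ with an integer $N\ge1$. Split each horizontal segment into its parts inside and outside $Q_{\delta r}$. These have length at most $2\delta r$ and $2r$. By the Cauchy--Schwarz inequality,
\[
\fint_0^r\bigg(\int_{-r}^r|\partial_1V(\xi)|\,dx_1\bigg)^2dx_2\le4\big[G(r)-G(\delta r)\big]+4\delta\,G(\delta r).
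\]
By Lemma~\ref{lem:cacc-x}, $G(\delta r)\le c\,\Phi(r)$. Write $\Phi_j=\Phi(\theta^jR)$ and $G_j=G(\theta^jR)$. For $N$ large, depending only on the data, we obtain
\[
\Phi_{j+1}\le\tfrac12\Phi_j+c\,(G_j-G_{j+N})\qquad\text{for }j\ge1 .
\]
Sum over $k\le j\le l$, absorb, and let $l\to\infty$. Since $G_j$ is nonincreasing,
\[
\sigma_k:=\sum_{j\ge k}\Phi_j\le2\Phi_k+cNG_k\le c_1\Phi_{k-1}\qquad\text{for }k\ge1 .
\]
Here we used $\Phi_k\le\theta^{-2}\Phi_{k-1}$ and Lemma~\ref{lem:cacc-x}. As $\Phi_{k-1}=\sigma_{k-1}-\sigma_k$, it follows that $\sigma_k\le\frac{c_1}{1+c_1}\sigma_{k-1}$. Also $\sigma_0\le(1+c_1)\Phi_0$. So $\Phi_k$ decays geometrically, which gives \eqref{decay-x}.
\end{proof}

The interior counterpart of \eqref{decay-x} is known. If $\chi\in W^{2,p}(B_R)$ satisfies \eqref{flat} with $B_R$ in place of $Q_R$, then by \cite[Theorem~3.8]{DKS}, after decreasing $\alpha_o$,
\begin{equation}\label{decay-int}
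\fint_{B_\rho}|V(\xi)-(V(\xi))_{B_\rho}|^2dx\le c\Big(\frac\rho R\Big)^{2\alpha_o}\fint_{B_R}|V(\xi)-(V(\xi))_{B_R}|^2dx\qquad\text{for }\rho\le R .
\end{equation}

\section{H\"older Continuity}

\subsection{The time derivative}
In this subsection $\Omega\subset\R^n$ is any bounded open set, $1<p<\infty$, and $u$ is a weak solution to \eqref{St} on $I_R$.

\begin{proposition}\label{prop:camp}
Let $-1<\beta<\beta_o$, and suppose that
\[
\fint_{I_\rho}\norm{g-(g)_{I_\rho}}\,dt\le\Gamma\,(\rho/R)^\beta\qquad\text{for }0<\rho\le R .
\]
Then, for the same $\rho$,
\[
E(I_\rho)\le c_\beta\,(\rho/R)^{1+2\beta}\big[E(I_R)+R\,\Gamma^2\big].
\]
\end{proposition}

\begin{proof}
Let $r\le R$. Let $v$ be the weak solution on $I_r$ with the force $(g)_{I_r}$ that agrees with $u$ at the left endpoint. From \eqref{diff} we first get $\sup_{I_r}\norm{u-v}\le2\int_{I_r}\norm{g-(g)_{I_r}}\,dt$, and then
\[
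\int_{I_r}\norm{V(\E u)-V(\E v)}^2dt\le c\,\Gamma^2R^{-2\beta}r^{2+2\beta}.
\]
Apply \eqref{decay-t} to $v$. The nondecreasing function $Y(\rho)=\rho E(I_\rho)$ then satisfies
\[
Y(\rho)\le c\,(\rho/r)^{2+2\beta_o}Y(r)+c\,\Gamma^2R^{-2\beta}r^{2+2\beta}\qquad\text{for }\rho\le r .
\]
We conclude by Lemma~\ref{lem:iter}(b).
\end{proof}

\begin{thm}[Schauder estimate in time]\label{thm:time}
Let $0<\beta<\beta_o$ and $g\in C^\beta(I_R;L^2(\Omega))$, with seminorm $[g]_\beta$. Put $K=R^{-1/2}E(I_R)^{1/2}+R^\beta[g]_\beta$. Then $u\in C^1(I_{R/2};H)$, and for all $t\neq s$ in $I_{R/2}$,
\[
\norm{u_t(t)-u_t(s)}+\frac{\norm{V(\E u(t))-V(\E u(s))}}{|t-s|^{1/2}}\le c_\beta K\Big(\frac{|t-s|}R\Big)^\beta .
\]
Identity \eqref{slice} holds for every $t\in I_{R/2}$.
\end{thm}

\begin{proof}
Apply Proposition~\ref{prop:camp} on $I_{R/2}(s)$ for each $s\in I_{R/2}$, and then \eqref{rel2}. For $\rho\le R/4$ we obtain
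\[
\frac{E(I_\rho(s))}\rho+\fint_{I_\rho(s)}\norm{u_t-(u_t)_{I_\rho(s)}}^2dt\le c_\beta K^2(\rho/R)^{2\beta}.
\]
Campanato's characterization of H\"older spaces holds for functions with values in a Banach space. It gives the estimate for suitable representatives of $u_t$ and $V$. The map $V^{-1}$ is continuous from $L^2$ to $L^p$, and $u$ is continuous in $H$. So, by Korn's inequality, $u$ is continuous in $X$, and the representative of $V$ equals $V(\E u(t))$ for every $t$. Both sides of \eqref{slice} are now continuous in $t$.
\end{proof}

\subsection{The stationary system}
From here on $\Omega\subset\R^2$ is a bounded domain of class $C^{1,\gamma}$. Constants $c$ may also depend on $\Omega$, $\gamma$ and $q$.

\begin{thm}[Stationary]\label{thm:steady}
Let $1<p<\infty$, $q>2$ and $h\in L^q(\Omega)$. Suppose that $u\in X$ satisfies
\begin{equation}\label{steady}
\int_\Omega S(\E u):\E\phi\,dx=\int_\Omega h\cdot\phi\,dx\qquad\text{for all }\phi\in X .
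\end{equation}
Then, for some $\alpha=\alpha(p,\nu,L,q,\gamma)>0$,
\[
\norm{Du}_{C^\alpha(\overline\Omega)}\le c\,(1+\norm h_q)^{\frac1{p-1}} .
\]
\end{thm}

\begin{proof}
Let $\lambda=(1+\norm h_q)^{1/(p-1)}$. The field $u/\lambda$ solves \eqref{steady} with the force $\lambda^{1-p}h$ and the stress $\lambda^{1-p}S(\lambda\,\cdot)$, which satisfies \eqref{structure} with $\mu/\lambda$ in place of $\mu$. So we may assume $\norm h_q\le1$. Testing with $u$ then gives $\norm{Du}_p\le c$.

\emph{Step 1: flattening.} Fix a boundary point. Rigid motions preserve \eqref{structure}, so we may assume that the point is $0$ and that near it $\Omega=\{x_2>b(x_1)\}$, with $b\in C^{1,\gamma}$ and $b(0)=b'(0)=0$. With a standard mollifier $\varrho$ put
\[
\Theta(y)=\Big(y_1,\ y_2+\int\varrho(s)\,b(y_1-sy_2)\,ds\Big).
\]
This map is $C^1$ near $0$ and smooth for $y_2>0$, with
\[
|D\Theta-\mathrm{Id}|\le c|y|^\gamma,\qquad|D^2\Theta|\le c\,y_2^{\gamma-1}.
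\]
There is $r_o\in(0,1]$, depending only on $\Omega$, such that $\Theta$ is bi-Lipschitz on $Q_{r_o}$ and $\Omega\cap B_{r/2}\subset\Theta(Q_r)\subset\Omega$ for $r\le r_o$. By the chain rule,
\[
\big(\Lop(\phi\circ\Theta^{-1})\big)\circ\Theta=\Lop\phi+\Nop\phi,\qquad
|\Nop\phi|\le c\,r^\gamma\big(|D^2\phi|+|D\phi|/y_2\big)\quad\text{on }Q_r,
\]
with a linear differential operator $\Nop$. Hardy's inequality and Lemma~\ref{lem:korn} give
\begin{equation}\label{Nsmall}
\norm{\Nop\phi}_{L^p(Q_r)}\le c\,r^\gamma\norm{\Lop\phi}_{L^p(Q_r)}\qquad\text{for clamped }\phi .
\end{equation}

On the simply connected set $\Theta(Q_{r_o})$ write $u=D^\perp(\psi\circ\Theta^{-1})$. Hardy's inequality for $u\circ\Theta$ shows that $|D\psi|/y_2\in L^p(Q_{r_o})$. Hence $\psi\in W^{2,p}(Q_{r_o})$, and $\psi$ is clamped after we subtract a constant. Changing variables in \eqref{steady}, we get
\begin{equation}\label{transf}
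\int_{U_r}S(\Lop\psi+\Nop\psi):(\Lop\phi+\Nop\phi)\det D\Theta\,dy=\int_{U_r}\tilde h\cdot D\phi\,dy ,
\end{equation}
where $U_r=Q_r$ and $\norm{\tilde h}_{L^q}\le c$. This holds for $\phi\in C_c^\infty(U_r)$, and by density for $\phi\in W_0^{2,p}(U_r)$.

At an interior point $x$, \eqref{transf} holds on balls $U_r=B_r(x)\subset\Omega$, $r\le r_o$, with $\Theta$ the identity and $\Nop=0$. We treat the two situations together.

\emph{Step 2: comparison.} Let $[\,\cdot\,]_s$ be the averaged $L^s$ norm on $U_r$, and put
\[
M(r)=1+[V(\Lop\psi)]_2,\qquad e(r)=\min_{Z}\,[V(\Lop\psi)-Z]_2 .
\]
Here $Z$ runs over $\Sigma$ at a boundary point and over $\Sym$ at an interior point. With $\ell=M(r)^{2/p}$ we have $[1+|\Lop\psi|]_p\le c\,\ell$. For $\sigma=\min\{1,p-1\}$, \eqref{structure} implies
\[
|S(\xi+\zeta)-S(\xi)|\le c\,(1+|\xi|+|\zeta|)^{p-1-\sigma}|\zeta|^\sigma .
\]
By \eqref{Nsmall}, it follows that $[S(\Lop\psi+\Nop\psi)-S(\Lop\psi)]_{p'}\le c\,r^{\gamma\sigma}\ell^{p-1}$. Further, $|\det D\Theta-1|\le c\,r^\gamma$ and $[\tilde h]_2\le c\,r^{-2/q}$. For $\phi\in W_0^{2,p}(U_r)$, the inequalities of Sobolev and Korn give $[D\phi]_2\le c\,r[\Lop\phi]_p$. So \eqref{transf} yields
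\[
\bigg|\fint_{U_r}S(\Lop\psi):\Lop\phi\,dy\bigg|\le c\,r^{2\delta}\ell^{p-1}[\Lop\phi]_p,\qquad2\delta:=\min\Big\{\gamma\sigma,1-\frac2q\Big\}.
\]
Let $\chi$ minimize $\int_{U_r}W(\Lop\chi)\,dy$ in $\psi+W_0^{2,p}(U_r)$. It solves \eqref{flat} on $U_r$, and $[\Lop\chi]_p\le c\,\ell$ by minimality. Taking $\phi=\psi-\chi$ and using \eqref{equiv}, we find
\[
[V(\Lop\psi)-V(\Lop\chi)]_2\le c\,r^\delta M(r).
\]

\emph{Step 3: iteration.} Apply \eqref{decay-x} or \eqref{decay-int} to $\chi$. For some $\theta\in(0,1)$ depending only on the data,
\begin{equation}\label{e-iter}
e(\theta r)\le\tfrac12e(r)+c\,r^\delta M(r).
\end{equation}
The optimal $Z$ for $e(r)$ is an orthogonal projection of $V(\Lop\psi)$, so $|Z|\le M(r)-1$. Hence $M(\theta r)\le M(r)+\theta^{-1}e(r)$. Consequently $\tilde M=M+2\theta^{-1}e$ satisfies
\[
\tilde M(\theta r)\le(1+c\,r^\delta)\tilde M(r).
\]
The product of these factors over $r=\theta^jR$ is bounded, and $e\le M$. This proves the first of the estimates
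\begin{equation}\label{Me}
M(\rho)\le c\,M(R),\qquad e(\rho)\le c\,(\rho/R)^{\alpha_1}\big[e(R)+R^{\alpha_1}M(R)\big]\qquad\text{for }\rho\le R .
\end{equation}
The second follows by iterating \eqref{e-iter}, if $\alpha_1\in(0,\delta]$ is chosen with $\theta^{\alpha_1}>\frac12$.

\emph{Step 4: conclusion.} At a boundary point take $R=r_o$. Then \eqref{Me} gives $M(\rho)\le c$ and $e(\rho)\le c\rho^{\alpha_1}$. By \eqref{equiv} and \eqref{Nsmall},
\[
\fint_{Q_\rho}|V(\E u)\circ\Theta-V(\Lop\psi)|^2dy\le c\fint_{Q_\rho}(1+|\Lop\psi|+|\Nop\psi|)^{p-1}|\Nop\psi|\,dy\le c\rho^\gamma .
\]
Since $\gamma\ge2\alpha_1$, we conclude that for $x\in\partial\Omega$, $\rho\le r_o/2$ and $\Omega_\rho=\Omega\cap B_\rho(x)$,
\begin{equation}\label{camp-x}
\fint_{\Omega_\rho}|V(\E u)|^2dy\le c,\qquad\fint_{\Omega_\rho}|V(\E u)-(V(\E u))_{\Omega_\rho}|^2dy\le c\rho^{2\alpha_1}.
\end{equation}
For $\rho\ge r_o/2$, \eqref{camp-x} holds at every $x\in\overline\Omega$ by the energy bound.

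Now let $x\in\Omega$. If $\rho\ge\dist(x,\partial\Omega)$, then $B_\rho(x)$ lies in a ball of radius $2\rho$ centred on $\partial\Omega$, and \eqref{camp-x} follows. Thus it holds for $\rho\ge R:=\min\{\dist(x,\partial\Omega),r_o\}$. The interior version of \eqref{Me} extends it to $\rho<R$.

By Campanato's theorem, $V(\E u)$ is bounded in $C^{\alpha_1}(\overline\Omega)$. So $\E u$ is bounded in $C^\alpha(\overline\Omega)$ with $\alpha=\alpha_1\min\{1,2/p\}$. By \eqref{korn0}, the mean oscillation of $Du$ on any ball $B_\rho\subset\Omega$ is at most $c\rho^\alpha$. Therefore
\[
|Du(x)-Du(y)|\le c|x-y|^\alpha\qquad\text{if }|x-y|\le\tfrac14\dist(x,\partial\Omega).
\]
In a Lipschitz domain, summation along chains of Whitney balls extends this to all $x,y\in\Omega$. Together with $\norm{Du}_p\le c$, this proves the theorem.
\end{proof}

\begin{corollary}\label{cor:steady}
Let $p>\frac32$ and $f\in L^q(\Omega)$, $q>2$. Then \eqref{NS} has a time-independent solution in $X\cap C^{1,\alpha}(\overline\Omega)$ for some $\alpha>0$.
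\end{corollary}

\begin{proof}
For $v\in X\cap C^1(\overline\Omega)$ and $\lambda\in[0,1]$, let $u$ be the unique solution to \eqref{steady} with $h=\lambda(f-(v\cdot D)v)$. By Theorem~\ref{thm:steady} and uniqueness, the map $(v,\lambda)\mapsto u$ is compact and continuous in the $C^1$ norm. It vanishes for $\lambda=0$. By the Leray--Schauder theorem it suffices to bound its fixed points.

Testing with $u$ gives $\norm{Du}_p\le C$. For $p>2$ we conclude by \eqref{conv} and Theorem~\ref{thm:steady}. For $p\le2$ let $2<\tilde q\le q$ and $\tilde q<m<\frac{2p}{2-p}$, and put $\frac1s=\frac1{\tilde q}-\frac1m$. Then $s>p'\ge p$, and
\[
\norm{Du}_\infty^{p-1}\le C\big(1+\norm u_m\norm{Du}_s\big)\le C\big(1+\norm{Du}_\infty^{1-p/s}\big).
\]
As $\tilde q\to2$ and $m\to\frac{2p}{2-p}$, the exponent $1-p/s$ tends to $2-p<p-1$. This gives the bound.
\end{proof}

\subsection{The evolutionary system}
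We combine the two estimates, keeping track of the length of the time interval.

\begin{thm}[Evolutionary]\label{thm:evol}
Let $1<p<\infty$, $q>2$, $0<\beta<\beta_o$ and $R\le1$. Let $u$ be a weak solution to \eqref{St} on $I_R$ with
\begin{equation}\label{evol-hyp}
\sup_{I_R}\norm u+\int_{I_R}\norm{Du}_p^p\,dt+R\sup_{I_R}\norm g_q+R^{1+\beta}[g]_\beta\le A .
\end{equation}
For every $\eps\in(0,1]$ there are $\alpha=\alpha(p,\nu,L,q,\gamma,\beta,\eps)>0$ and a constant $C$, which depends in addition on $\Omega$ and $A$, such that
\begin{equation}\label{evol}
\norm{u_t(t)}\le CR^{-1},\qquad\norm{Du(t)}_{C^\alpha(\overline\Omega)}\le CR^{-\frac{1+\eps}{p-1}}\qquad\text{for }t\in I_{R/4}.
\end{equation}
Moreover, $Du\in C^{\alpha/(2+\alpha)}(\overline\Omega\times I_{R/4})$.
\end{thm}

\begin{proof}
We have $E(I_R)\le\fint_{I_R}\norm V^2dt\le C/R$, so Theorem~\ref{thm:time} applies with $K\le C/R$. It gives $\norm{V(t)}\le CR^{-1/2}$ on $I_{R/2}$. By Sobolev's embedding in the plane,
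\[
\norm{u(t)}_{2p}\le c\norm{Du(t)}_p\le CR^{-1/p}\le CR^{-1}\qquad\text{on }I_{R/2}.
\]
Fix $t\in I_{R/4}$. For $\tau\in(0,1]$ let $w_\tau$ be the mean of $u_t$ over $I_{\tau R/4}(t)$, which is a difference quotient of $u$. Then
\[
\norm{u_t(t)-w_\tau}\le CR^{-1}\tau^\beta,\qquad\norm{w_\tau}_{2p}\le CR^{-2}\tau^{-1},\qquad\norm{w_1}\le CR^{-1}.
\]
With $\tau=1$ this gives the first estimate in \eqref{evol}. For $\lambda\ge1$ take $\tau=\lambda^{-1/(2p')}$. By Chebyshev's inequality,
\[
\big|\{R^2|u_t(t)|>\lambda\}\big|\le C\tau^{2\beta}\lambda^{-2}+C(\tau\lambda)^{-2p}=C\lambda^{-2-\beta/p'}+C\lambda^{-p-1}.
\]
Both exponents are smaller than $-2$. Hence $\norm{u_t(t)}_{q_1}\le CR^{-2}$ for some $q_1\in(2,q]$. Interpolating with the bound in $L^2$, we find $q_2\in(2,q_1]$ such that
\[
\norm{g(t)-u_t(t)}_{q_2}\le CR^{-1-\eps}.
\]
Since \eqref{slice} holds at time $t$, Theorem~\ref{thm:steady} gives the second estimate in \eqref{evol}.

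For continuity in time, apply the interpolation inequality
\[
\norm{Dw}_\infty\le c\,r^\alpha\norm{Dw}_{C^\alpha(\overline\Omega)}+c\,r^{-2}\norm w,\qquad0<r\le1,
\]
to $w=u(t)-u(s)$, with $r=|t-s|^{1/(2+\alpha)}$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:unique}]
Fix $0<\beta<\min\{\beta_o,\gamma,1/p\}$. Case (b) of Theorem~\ref{thm:main} follows at once from Theorem~\ref{thm:evol}.

In case (a) let $g=f-(u\cdot D)u$. We may assume $q\le p$. For $t_o\in(0,T)$ put $R=R(t_o)=\frac12\min\{t_o,T-t_o,1\}$. We claim that \eqref{evol-hyp} holds on $I_R(t_o)$ with $A$ independent of $t_o$. Below, $C$ may depend on $f$, $T$ and the energy norms of $u$, but not on $t_o$. By \eqref{conv},
\begin{equation}\label{gV}
\norm{g(t)}_q\le C\big(1+\norm{V(t)}^2\big)^{2/p}.
\end{equation}
For $b\in[0,1]$ consider the statement
\begin{equation}\label{Ab}
\fint_{I_\rho(t_o)}\norm V^2dt\le\frac CR\Big(\frac R\rho\Big)^b\qquad\text{for all }t_o\in(0,T),\ 0<\rho\le R .
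\end{equation}
It is true for $b=1$. Suppose it holds for some $b$. By \eqref{gV}, Jensen's inequality and $R\le1$,
\[
\fint_{I_\rho(t_o)}\norm g\,dt\le\frac CR\Big(\frac\rho R\Big)^{-2b/p}.
\]
Since $p>2$, the exponent $-2b/p$ lies in $(-1,0]$. So Proposition~\ref{prop:camp} gives
\begin{equation}\label{Eb}
E(I_\rho(t_o))\le\frac CR\Big(\frac\rho R\Big)^{1-4b/p}.
\end{equation}
Now sum the inequalities $\norm{(V)_{I_{\rho/2}}-(V)_{I_\rho}}\le(2E(I_\rho))^{1/2}$ over dyadic radii. If $4b<p$, we obtain \eqref{Ab} with exponent $0$. Otherwise we use $1-4b/p\ge-2b/p$ and obtain \eqref{Ab} with $2b/p$ in place of $b$. As $2/p<1$, finitely many steps lead to \eqref{Ab} and \eqref{Eb} with $b=0$.

We have $R(t)\sim R(t_o)$ for $t\in I_R(t_o)$. Arguing with Campanato's theorem as in Theorem~\ref{thm:time}, we get
\[
\norm{V(t)}^2\le\frac CR,\qquad d(t,s)^2\le\frac CR\,\frac{|t-s|}R\qquad\text{for }t,s\in I_R(t_o).
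\]
For $p>2$, \eqref{equiv} implies $|\xi-\zeta|^p\le c|V(\xi)-V(\zeta)|^2$. By Korn's inequality,
\[
\norm{Du(t)}_p\le CR^{-1/p},\qquad\norm{Du(t)-Du(s)}_p\le CR^{-1/p}\Big(\frac{|t-s|}R\Big)^{1/p}.
\]
With \eqref{conv} and \eqref{hyp}, this gives $\sup_{I_R}\norm g_q+R^\beta[g]_\beta\le CR^{-2/p}\le CR^{-1}$, which proves the claim.

Theorem~\ref{thm:evol} now yields case (a) of Theorem~\ref{thm:main}. Since $\eps$ is arbitrary, it also yields the bound in Theorem~\ref{thm:unique}. As $\frac1{p-1}<1$, it follows that $Du\in L^1(0,T';L^\infty(\Omega))$ for every $T'<T$.

Let $v$ be another weak solution and $w=u-v$. Since $\skp{(v\cdot D)w}{w}=0$, estimate \eqref{diff} gives
\[
\norm{w(t)}^2\le\norm{w(0)}^2+2\int_0^t\norm{Du}_\infty\norm w^2ds .
\]
Uniqueness follows from Gronwall's lemma.
\end{proof}

\begin{corollary}\label{cor:crit}
Let $1<p\le2$ and assume \eqref{structure} and \eqref{hyp}. Let $u$ be a weak solution to \eqref{NS} with $Du\in L^\infty(0,T;L^\ell(\Omega))$ for some $\ell>2$. Then $Du$ is H\"older continuous on $\overline\Omega\times[t_1,t_2]$ whenever $0<t_1<t_2<T$.
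\end{corollary}

\begin{proof}
The force $g=f-(u\cdot D)u$ is bounded in $L^{\min\{q,\ell\}}(\Omega)$. By Proposition~\ref{prop:camp} with $\beta=0$, the function $V$ is locally $\frac12$-H\"older continuous with values in $L^2$. For $p\le2$, \eqref{equiv} gives
\[
|\xi-\zeta|\le c\,|V(\xi)-V(\zeta)|\,(1+|\xi|+|\zeta|)^{\frac{2-p}2}.
\]
By the inequalities of H\"older and Korn, $Du$ is locally H\"older continuous with values in $L^p$. By interpolation, the same is true in $L^s$ for $2<s<\ell$. Estimate \eqref{conv}, with $s$ in place of $p$, shows that $g$ is locally H\"older continuous with values in $L^2$. So Theorem~\ref{thm:evol} applies.
\end{proof}

\end{document}
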